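\documentclass[a4paper,fontsize=10pt,parskip=half,abstracton]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\newcommand{\C}{\operatorname{C}}
\newcommand{\Z}{\operatorname{Z}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Lin}{\operatorname{Lin}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
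\newcommand{\wt}{\widetilde}
\newcommand{\ul}{\underline}

\title{The conductor of an irreducible character is the order of an eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}\noindent
Let $\chi$ be an irreducible character of a finite group $G$ with conductor $n$. We prove that
some element of $G$ has an eigenvalue of order $n$ in a representation affording $\chi$. This
strong form of Feit's Conjecture was proposed by Boltje, Kleshchev, Navarro and Tiep, who
established it for solvable groups. The proof depends on the classification of the finite simple
groups.
\end{abstract}

\section{Introduction}
Let $\chi$ be an irreducible character of a finite group $G$. Its \emph{conductor} $c(\chi)$ is the
least $n$ such that the $n$-th cyclotomic field contains all values of $\chi$. Feit~\cite{Feit}
asked whether $G$ must have an element of order $c(\chi)$. The case of two prime divisors goes back
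to Brauer~\cite{Brauer}, and solvable groups were treated in \cite{AC,FT}. Boltje, Kleshchev,
Navarro and Tiep~\cite{BKNT} reduced the question to an inductive condition on simple groups. This
condition has been checked for alternating groups, sporadic groups and some groups of small rank
(see \cite{BKNT,Tapp}).

The same authors conjectured that $c(\chi)$ is even the order of a linear constituent of a
restriction of $\chi$ (see \cite[Conjecture~E]{BKNT} and \cite[Conjecture~A]{BN}). Equivalently,
it is the order of an eigenvalue. They proved this for solvable groups, and the sporadic simple
groups have been checked by computer. The stronger conjecture has not been reduced to simple groups
(see \cite{BN}), and the survey \cite{Hung} lists it as open even for simple groups. We prove it in
general.

\begin{Theorem}\label{main}
Let $\chi$ be an irreducible character of a finite group $G$, afforded by a representation
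$\mathcal{R}$. Then there exists $g\in G$ such that $\mathcal{R}(g)$ has an eigenvalue of order
$c(\chi)$.
\end{Theorem}

Our first step resembles the method of Sambale~\cite{Sambale}. He determines generalized decomposition
matrices without knowing the centralizers, by using congruences between matrices indexed by pairs
of characters. These come from the integrality of the Broué--Puig construction, and they are
combined with the fact that $p$-conjugate characters have equal decomposition numbers. We use
analogous properties of the matrices of the Brauer lifts, for several primes at once. The resulting
congruence modulo $2$ disposes of all irrationalities of even degree. The irrationalities of odd
degree cause trouble only in classical groups. There we descend to Levi subgroups and carry the
eigenvalues back by Smith theory.

The following notation will be used. We identify the Galois group $\Gamma$ of the maximal abelian
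extension of $\mathbb{Q}$ with $\prod_p\Gamma_p$, where $\Gamma_p:=\mathbb{Z}_p^\times$. It acts on
characters, and by exponentiation on elements of finite order. The $p$-component of $\tau\in\Gamma$
is $\tau_p$, and $\iota_p:=-1\in\Gamma_p$. The stabilizer of a character $\chi$ is $\Gamma(\chi)$.
We write $\Lin(G)$ for the group of linear characters of $G$. The order of $x$ is $o(x)$, and $x_J$
is its $J$-part for a set of primes $J$. The eigenvalues of $\mathcal{R}(g)$ are called
\emph{eigenvalues of $\chi$ at $g$}. After passing to a power of $g$, it is enough to find one whose
order is divisible by $c(\chi)$. For Clifford theory we refer to \cite{Isaacs}, and for groups of
Lie type to \cite{CE,GM}.

\section{The general method}
In this section we derive Theorem~\ref{main} from Proposition~\ref{simple}, which is a statement on
quasisimple groups.

\subsection{Step 1: Establish a congruence}
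Let $n:=c(\chi)$ and $\overline{\Gamma}:=\Gamma/\Gamma(\chi)$. Let $p$ be a prime divisor of $n$,
and let $p^a$ be the $p$-part of $n$. If $a=1$, we call $p$ \emph{tame} and let $I_p$ be the image
of $\Gamma_p$ in $\overline{\Gamma}$. Otherwise $p$ is \emph{wild} and $I_p$ is the image of
$1+p^{a-1}\mathbb{Z}_p$. The minimality of $n$ gives $I_p\ne1$, and $|I_p|=p$ in the wild case. A
tame prime has \emph{even} or \emph{odd type} according to the parity of $|I_p|$.

\begin{Lemma}\label{cong}
Suppose that some $\xi\in\Lin(\overline{\Gamma})$ is non-trivial on $I_p$ whenever $p$ is wild or of
odd type. Then Theorem~\ref{main} holds for $\chi$.
\end{Lemma}
\begin{proof}
For $p\mid n$ choose an integer $m_p\equiv1\pmod{|G|_{p'}}$ which modulo $|G|_p$ is congruent to
$0$ if $p$ is tame, and to $1+p^{a-1}$ if $p$ is wild. The Adams operations
$(\Psi_pf)(g):=f(g^{m_p})$ commute with each other and preserve generalized characters. For wild
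$p$, $\Psi_p$ acts on the Galois conjugates of $\chi$ as a generator of $I_p$. For tame $p$,
$\Psi_p\chi^\tau$ is the Brauer lift of the restriction of $\chi^\tau$ to the $p$-regular elements.
Hence it depends only on the coset $\tau I_p$.

Assume that no eigenvalue of $\chi$ has order divisible by $n$. Then every eigenvalue $\omega$ of a
Galois conjugate of $\chi$ satisfies $\omega^{m_p}=\omega$ for some $p\mid n$. As in \cite{BN}, it
follows that $\prod_{p\mid n}(1-\Psi_p)$ annihilates all these conjugates. In particular, it
annihilates
\[\Xi:=\sum_{\tau\in\overline{\Gamma}}\xi(\tau)^{-1}\chi^\tau.\]
If $p$ has odd type, then $\Psi_p\Xi=0$. If $p$ is wild, then $(1-\Psi_p)\Xi$ is a non-zero multiple
of $\Xi$. Let $\pi$ be the set of primes of even type, and let $\Psi_J:=\prod_{p\in J}\Psi_p$. We
obtain
\[0=\sum_{J\subseteq\pi}(-1)^{|J|}(\Psi_J\Xi,\chi).\]
The term for $J=\varnothing$ equals $1$. Now let $p\in J$. The integers $(\Psi_J\chi^\tau,\chi)$ are
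constant on the cosets of $I_p$, and $\sum_{\rho\in I_p}\xi(\rho)^{-1}$ is $0$ or the even number
$|I_p|$. Therefore $(\Psi_J\Xi,\chi)$ is twice an algebraic integer. This is a contradiction.
\end{proof}

\subsection{Step 2: Pass to subgroups}
Let $\Z(G)\le H\le G$, and let $\psi\in\Irr(H)$ lie over the same character of $\Z(G)$ as $\chi$. We
call $(H,\psi)$ a \emph{descendant} of $(G,\chi)$ if the following conditions hold.
\begin{enumerate}[(D1)]
\item If $\tau\in\Gamma$ and $\nu\in\Lin(G)$ satisfy $\psi^\tau=\psi\nu_H$, then $\chi^\tau=\chi\nu$.
\item Let $\omega$ be an eigenvalue of $\psi$ at $h\in H$, and let $\epsilon$ be a root of unity.
Then $\chi$ has an eigenvalue $\omega'$ at $h$ such that $o(\epsilon\omega)$ divides
$o(\epsilon\omega')$.
\end{enumerate}
This relation is transitive. A pair is \emph{minimal} if it has no descendant with $H<G$. By (D1),
$c(\chi)$ divides $c(\psi)$. By (D2), it therefore suffices to prove Theorem~\ref{main} for minimal
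pairs.

If $\chi=\psi^G$, then $(H,\psi)$ is a descendant. Thus, in a minimal pair $\chi$ is homogeneous on
every normal subgroup. Moreover, a minimal pair stays minimal when the kernel of $\chi$ is factored
out.

\subsection{Step 3: Control extensions of characters}
Let $q\ne r$ be primes with $r$ odd, and let $\sigma\ne1$ be an $r$-element of $\Gamma_q$. Then
$\sigma-1$ is a unit in $\mathbb{Z}_q$. Hence $\sigma$ fixes an element of finite order if and only
if that order is prime to $q$.

Suppose that $\sigma$ fixes $\theta\in\Irr(N)$, and let $\mathcal{R}$ afford $\theta$. Let
$a\in\Aut(N)$ be an $r$-element fixing $\theta$. Choose a matrix $P$ of $r$-power order such that
$P\mathcal{R}(x)P^{-1}=\mathcal{R}(a(x))$ for $x\in N$. By Gallagher's Theorem there is a root of
unity $\lambda_\theta(a)$ with
\[\tr(\mathcal{R}(x)P)^\sigma=\lambda_\theta(a)\tr(\mathcal{R}(x)P)\qquad(x\in N).\]
It does not depend on $P$. We say that $\sigma$ \emph{twists} $\theta$ if $\lambda_\theta(a)\ne1$ for
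some $a$.

\begin{Lemma}\label{twist}
Assume in addition that $N\unlhd G$ and that $\theta$ is $G$-invariant. Then $\theta$ extends to a
character $\widehat{\theta}$ of a central extension $\widehat{G}$ of $G$ by a cyclic $q'$-group, such
that $\widehat{\theta}^\sigma=\widehat{\theta}\lambda$ for some $\lambda\in\Lin(G/N)$ of $r$-power
order. If an $r$-element $g\in G$ induces $a$ on $N$, then $\lambda(g)=\lambda_\theta(a)$.
\end{Lemma}
\begin{proof}
The class in $\mathrm{H}^2(G/N,\mathbb{C}^\times)$ attached to $\theta$ is fixed by $\sigma$, so its
order is prime to $q$. The usual construction yields $\widehat{G}$ and $\widehat{\theta}$, with $N$
embedded as a normal subgroup of $\widehat{G}$. By Gallagher's Theorem,
$\widehat{\theta}^\sigma=\widehat{\theta}\lambda$ for a unique $\lambda\in\Lin(\widehat{G}/N)$. It is
trivial on the central $q'$-group, so $\lambda\in\Lin(G/N)$. Since $\sigma-1$ is a unit, we may
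multiply $\widehat{\theta}$ by a linear character of $q$-power order to make $o(\lambda)$ prime to
$q$. Then $\lambda^\sigma=\lambda$, and consequently $\lambda^{o(\sigma)}=1$. For the last claim,
lift $g$ to an $r$-element of $\widehat{G}$.
\end{proof}

\subsection{Step 4: Analyze minimal pairs}
Let $X$ be the universal covering group of a non-abelian simple group. We call $\eta\in\Irr(X)$
\emph{terminal} if there is a minimal pair $(G,\chi)$ with $\chi$ faithful and a subgroup $E\unlhd G$
with the following properties. The group $E$ is a quotient of some $X^k$ by a central subgroup, $G$
permutes its $k$ components transitively, and $\chi_E$ is a multiple of
$\eta\times\dots\times\eta$. The next result will be proved in Section~\ref{secproof}.

\begin{Proposition}\label{simple}
Let $\eta$ be terminal. Let $q\ge11$ be a prime different from $13$, and let $r\ne q$ be an odd
prime.
\begin{enumerate}[(i)]
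\item If $\Gamma_q$ fixes $\eta$, then no $r$-element of $\Gamma_q$ twists $\eta$.
\item Let $R\ni q$ be a finite set of primes $u\ge7$ such that every $\iota_u$ fixes $\eta$. Let
$\Delta$ be the Sylow $r$-subgroup of $\prod_{u\in R\cup\{r\}}\Gamma_u$. Then there is a prime
$q'\ne q$ such that, for $\tau\in\Delta$,
\begin{equation}\label{short}
\eta^\tau=\eta\ \text{ and }\ \tau_{q'}=1\quad\Longrightarrow\quad\eta^{\tau_q}=\eta.
\end{equation}
\end{enumerate}
\end{Proposition}

We write $\Gamma^*(\chi)$ for the group of all $\rho\in\Gamma$ with $\chi^\rho\in\chi\Lin(G)$.

\begin{Lemma}\label{minimal}
Let $(G,\chi)$ be minimal, and let $q\ge11$ be a prime different from $13$. Then one of the following
holds.
\begin{enumerate}[(a)]
\item Let $\tau\in\Gamma$ be such that $\tau_q$ is an $r$-element for an odd prime $r\ne q$. If
$\chi^\tau=\chi\nu$ for some $\nu\in\Lin(G)$ of order prime to $q$, then $\tau_q$ fixes $\chi$.
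\item There is a terminal character $\eta$ which is fixed by $\Gamma^*(\chi)$, but not by $\Gamma_q$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We use induction on $|G:\Z(G)|$ and may assume that $\chi$ is faithful. Suppose that (b) fails. Let
$\tau$ and $\nu$ be as in (a), with $\sigma:=\tau_q\ne1$. Restriction to $Z:=\Z(G)$ shows that
$\sigma$ fixes the $q$-part of the central character. Hence $Z$ is a $q'$-group, and we are done if
$G=Z$. Otherwise let $N/Z$ be a chief factor of $G$, and let $\theta$ be the irreducible constituent
of $\chi_N$. We claim that $\sigma$ fixes $\theta$, and that $\lambda_\theta(a)=1$ whenever $a$ is
induced by an $r$-element of $G$.

Let $N/Z$ be abelian. If it were a $q$-group, then $N$ would be abelian. Since $\chi_N$ is faithful
and homogeneous, $N$ would be central. Thus $N$ is a $q'$-group, and the claim is clear.

Let $N/Z$ be non-abelian. Then $N=EZ$ with $E:=N'$, and $\theta_E=\eta\times\dots\times\eta$ for a
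terminal $\eta$. As $E$ is perfect, $\Gamma^*(\chi)$ fixes $\eta$. Since (b) fails, $\Gamma_q$ fixes
$\eta$, and so $\sigma$ fixes $\theta$. We may build the matrix $P$ of Step~3 by tensor induction
along the cycles of $a$ on the components. This expresses $\lambda_\theta(a)$ as a product of numbers
$\lambda_\eta(a')$. These equal $1$ by Proposition~\ref{simple}(i), and the claim is proved.

By Lemma~\ref{twist} we now have $\widehat{\theta}^\sigma=\widehat{\theta}$. Write
$\chi=\widehat{\theta}\beta$ with $\beta\in\Irr(G_1)$, where $G_1:=\widehat{G}/N$. Note that
$|G_1:\Z(G_1)|\le|G:N|<|G:Z|$. If $\rho\in\Gamma$ and $\nu'\in\Lin(G)$ satisfy
$\theta^\rho=\theta\nu'_N$, then
\begin{equation}\label{kappa}
\widehat{\theta}^\rho=\widehat{\theta}\nu'\kappa\quad\text{for some }\kappa\in\Lin(G_1),\qquad\text{and}
\qquad\chi^\rho=\chi\nu'\iff\beta^\rho=\beta\kappa^{-1}.
\end{equation}

We show that $(G_1,\beta)$ is minimal. Let $(H_1,\beta_1)$ be a descendant. The product
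$\psi:=\widehat{\theta}\beta_1$ is an irreducible character of the corresponding subgroup $H$ with
$N\le H\le G$. If $\psi^\rho=\psi\nu'_H$, then $\theta^\rho=\theta\nu'_N$ and
$\beta_1^\rho=\beta_1\kappa^{-1}$. Hence $\beta^\rho=\beta\kappa^{-1}$, and \eqref{kappa} gives (D1)
for $\psi$. An eigenvalue of $\psi$ is a product of an eigenvalue of $\widehat{\theta}$ and one of
$\beta_1$. We obtain (D2) by absorbing the first factor into $\epsilon$. Therefore $H=G$ and
$H_1=G_1$.

By \eqref{kappa} we have $\Gamma^*(\chi)\le\Gamma^*(\beta)$. So (b) fails for $\beta$, and (a) holds
for $\beta$ by induction. Apply \eqref{kappa} to $\tau$ and $\nu$. Since $\sigma$ commutes with
$\tau$ and fixes $\widehat{\theta}$ and $\nu$, it fixes $\kappa$. Thus $o(\kappa)$ is prime to $q$,
and (a) yields $\beta^\sigma=\beta$. It follows that $\chi^\sigma=\chi$.
\end{proof}

\subsection{Step 5: Construct $\xi$}
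Let $(G,\chi)$ be minimal, and let $R$ be the set of primes of odd type. Every $u\in R$ satisfies
$u\ge7$, and $\iota_u$ fixes $\chi$. We call a prime \emph{relevant} if it is wild or lies in $R$.

If $7$ or $13$ lies in $R$, then the corresponding group $I_7$ or $I_{13}$ has order $3$. A $3$-group
is not the union of three proper subgroups. Hence some character of $\overline{\Gamma}$ of $3$-power
order is non-trivial on $I_u$ for all relevant $u\in\{3,7,13\}$. For every wild prime $u\ne3$ we
multiply it by a character of $u$-power order which is non-trivial on $I_u$. Call the product $\xi$.

Now let $q\in R\setminus\{7,13\}$. Put $\vartheta:=\chi$ in case (a) of Lemma~\ref{minimal}, and
$\vartheta:=\eta$ in case (b). Then $\Gamma(\chi)\le\Gamma(\vartheta)$, and the image of $\Gamma_q$
in $\Gamma/\Gamma(\vartheta)$ is a non-trivial quotient of $I_q$. Let $r$ be a prime divisor of its
order. Then $r$ is odd and $r\ne q$. In both cases \eqref{short} holds for $\vartheta$ and a suitable
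$q'$. Consider the subgroup of $\Delta$ generated by $\Delta\cap\Gamma(\vartheta)$ and the groups
$\Delta\cap\Gamma_u$ with $u\ne q,q'$. By \eqref{short} it does not contain $\Delta\cap\Gamma_q$. So
some character of $\Delta$ is trivial on this subgroup, but not on $\Delta\cap\Gamma_q$. Extend it to
a character $\xi'$ of $\Gamma/\Gamma(\vartheta)$ of $r$-power order. Then
$\xi'\in\Lin(\overline{\Gamma})$ is non-trivial on $I_q$, and trivial on $I_u$ for all relevant
$u\ne q,q'$.

Suppose that $\xi$ is trivial on $I_q$. Then $\xi\xi'$ and $\xi\xi'^{-1}$ are both non-trivial on
$I_q$. If $q'$ is relevant and both are trivial on $I_{q'}$, then so are $\xi'$ and $\xi$, because
$\xi'$ has odd order. Hence we can replace $\xi$ by one of these two characters without losing any
relevant prime. After doing this for every $q$, the hypothesis of Lemma~\ref{cong} is satisfied. It
only remains to prove Proposition~\ref{simple}.

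\section{Proof of Theorem~\ref{main}}\label{secproof}
We prove Proposition~\ref{simple} and keep its notation. Let $S:=X/\Z(X)$.

\subsection{The alternating, sporadic and exceptional covering groups}
Let $S$ be alternating, sporadic or the Tits group, or let $S$ be of Lie type with $\eta$ non-trivial
on the exceptional part of the Schur multiplier. Then the stabilizer of $\eta$ in $\Out(S)$ is a
$2$-group. Indeed, $\Out(S)$ is a $2$-group unless $S$ is $L_3(4)$, $U_6(2)$, $O_8^+(2)$, $Sz(8)$ or
${}^2E_6(2)$. In these five cases its odd part has order $3$ and acts without fixed points on the
exceptional part of the multiplier (see \cite[Section~6.1]{GLS}). Hence every $r$-element of
$\Aut(X)$ fixing $\eta$ is inner, and (i) follows.

Let $S=A_n$ with $n\ne6,7$. The classes of $X$ above a given cycle type form an orbit of the abelian
$2$-group $\Z(X)\times S_n/A_n$. The group $\Delta$ preserves this orbit and commutes with the
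action. Therefore $\Delta$ fixes all classes and all characters of $X$, and (ii) holds.

For the finitely many other groups the multiplier is a $\{2,3\}$-group. By \cite{Atlas}, the only
product of two distinct primes $\ge7$ which occurs as an element order is $119=7\cdot17$ in the
Monster. So no element of $X$ has order divisible by two primes congruent to $1$ modulo $r$. Let
$\tau\in\Delta$ fix $\eta$ with $\tau_r=1$. On each value $\eta(g)$ the element $\tau_q$ then acts
trivially or as $\tau$. Thus (ii) holds with $q'=r$.

\subsection{Preparations for the groups of Lie type}
From now on we may replace $X$ by $\bG^F$, where $\bG$ is a simple simply connected algebraic group
in characteristic $p$ and $F$ is a Steinberg endomorphism. Let $\eta$ belong to the Lusztig series
$\cE(X,s)$. A Galois conjugate $\eta^\rho$ lies in $\cE(X,s^\rho)$.

Let $\cC$ be the centralizer of $F$ in the group generated by the bijective endomorphisms of $\bG$.
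Then $\Aut(X)=\cC/\langle F\rangle$. There is a degree homomorphism $\cC\to\mathbb{Z}$ whose kernel
consists of the algebraic automorphisms, and the elements of positive degree are Steinberg
endomorphisms (see \cite[Sections~1.15 and~2.5]{GLS}). For $\cN\le\cC$ we write $\cN_0$ for the
subgroup of elements of degree $0$.

We call $\bG$ \emph{classical} if it has type $A$, type $B_n$ or $C_n$ with $n\ge3$, or type $D_n$
with $n\ge5$. In type $A$ put $\wt{\bG}:=\GL_n$, so that $\wt{X}:=\wt{\bG}^F=\GL_n^\varepsilon(q_0)$
is a general linear or unitary group. Otherwise put $\wt{\bG}:=\bG$ and $\wt{X}:=X$. In both cases
$\cC$ acts on $\wt{\bG}$.

Suppose that $\bG$ is classical but not of type $A$, or that it has type $E_7$ or $E_8$. Let
$\bG\le\bG^+$ be a regular embedding and $X^+:=(\bG^+)^F$. Both $\Z(X)$ and $X^+/X\Z(X^+)$ are
abelian $2$-groups. Choose $\eta^+\in\Irr(X^+)$ over $\eta$ with a central character of $2$-power
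order. Then an $r$-element $\rho\in\Gamma$ fixes $\eta$ if and only if it fixes $\eta^+$. Let
$(s^+,\upsilon)$ be the Jordan label of $\eta^+$, where $\upsilon$ is a unipotent character of the
centralizer of $s^+$. The odd part of $s^+$ lies in the derived subgroup of the dual group. By
Srinivasan--Vinroot~\cite{SV}, $(\eta^+)^\rho$ has label $((s^+)^\rho,\upsilon^\rho)$. Character
fields of unipotent characters have $2$-power degree, and they are rational for groups of classical
type (see \cite[Section~4.5]{GM}). Hence, for an $r$-element $\rho$,
\begin{equation}\label{jordan}
\eta^\rho=\eta\iff((s^+)^\rho,\upsilon)\text{ is conjugate to }(s^+,\upsilon).
\end{equation}
In particular, $\rho$ fixes $\eta$ if it fixes $s$.

The next lemma uses the duality involution studied by Prasad~\cite{Prasad}.

\begin{Lemma}\label{real}
Let $\sigma\in\Gamma_q$ be an $r$-element. Then $\sigma$ fixes $\eta$ and does not twist it in each
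of the following cases.
\begin{enumerate}[(a)]
\item $\bG$ has type $A$, and $\sigma$ fixes some $\wt{\eta}\in\Irr(\wt{X})$ over $\eta$.
\item $\bG$ is one of the other classical groups or has type $E_7$ or $E_8$, all simple factors of
$\C^\circ(s)$ have type $A$, $B$, $C$ or $D$, and $\sigma$ fixes $\eta$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We first find $\gamma\in\Aut(X)$ with $\overline{\eta}^\gamma=\eta$. In case (a) every element of
$\wt{X}$ is conjugate to its transpose. So we may take for $\gamma$ the transpose-inverse map,
composed with conjugation by a suitable element of $\wt{X}$. In case (b) let $\gamma_0$ be a
Chevalley automorphism of $\bG^+$ commuting with $F$. By \cite{SV} and \cite[Theorem~3.1]{CS}, the
characters $\overline{\eta^+}$ and $(\eta^+)^{\gamma_0}$ both have label $((s^+)^{-1},\upsilon)$.
Here we use that $\upsilon$ is rational and is fixed by the opposition symmetries of the simple
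factors. Now compose $\gamma_0^{-1}$ with a suitable diagonal automorphism.

In case (a), $\sigma$ acts on the constituents of $\wt{\eta}_X$ as an $r$-element $\delta$ of the
cyclic group $\wt{X}/\wt{X}_\eta$. The map $\vartheta\mapsto\overline{\vartheta}^\gamma$ fixes
$\eta$, commutes with $\sigma$ and inverts this group. Thus $\delta^2=1$, and so $\sigma$ fixes
$\eta$. Then it also fixes the Clifford correspondent of $\wt{\eta}$, which extends $\eta$ to
$\wt{X}_\eta$.

Let $A$ be the stabilizer of $\eta$ in $\Aut(X)$. Lemma~\ref{twist}, applied to $X\rtimes A$, gives
$\lambda\in\Lin(A)$ of odd order which agrees with $\lambda_\eta$ on $r$-elements. It is trivial on
the inner-diagonal automorphisms in $A$. In case (a) we have just seen this, and in case (b) they
form a $2$-group modulo $\Inn(X)$. Modulo the inner-diagonal automorphisms $\Aut(X)$ is abelian.
Hence $\lambda(a^\gamma)=\lambda(a)$ for $a\in A$. On the other hand, $\overline{\eta}^\gamma=\eta$
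implies $\lambda(a^\gamma)=\overline{\lambda(a)}$ by transport of structure. Therefore $\lambda=1$.
\end{proof}

\subsection{The classical groups}
Let $\bG$ be classical. Choose $\wt{\eta}\in\cE(\wt{X},\wt{s})$ over $\eta$. Let $J$ be a set of
primes $\ge7$ with $p\notin J$, and let $t:=\wt{s}_J$. The centralizer of $t$ in the dual group is a
Levi subgroup. By duality, $t$ corresponds to an $F$-stable Levi subgroup $\wt{\bL}_0\le\wt{\bG}$ and
a linear character $\hat{t}$ of $\wt{\bL}_0^F$. Explicitly, let $\wt{\eta}$ occur in the
Deligne--Lusztig character of $(\mathbf{T},\vartheta)$. Then $\wt{\bL}_0$ is generated by
$\mathbf{T}$ and the root subgroups whose coroots are killed by $\vartheta_J$, and $\hat{t}$ extends
$\vartheta_J$. The pair $(\wt{\bL}_0,\hat{t})$ is determined by $\wt{\eta}$ up to $X$-conjugacy. Its
construction commutes with $\cC$, and the pair of $\wt{\eta}\lambda$ is
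$(\wt{\bL}_0,\hat{t}\lambda_J)$ for $\lambda\in\Lin(\wt{X}/X)$.

Let $\cN$ be the group of all $\alpha\in\cC$ which normalize $\wt{\bL}_0$ and satisfy
\begin{equation}\label{defN}
\wt{\eta}^\alpha=\wt{\eta}\lambda,\qquad\hat{t}^\alpha=\hat{t}\lambda_J\qquad\text{for some }
\lambda\in\Lin(\wt{X}/X).
\end{equation}
Then $F\in\cN$. By the Frattini argument, $\Inn(X)\cN$ is the stabilizer of $\wt{\eta}_X$ in $\cC$.

\begin{Lemma}\label{descent}
Let $\bP<\bG$ be an $\cN_0$-stable parabolic subgroup with an $\cN$-stable Levi complement
$\bL\ge\wt{\bL}_0\cap\bG$. Assume that
\begin{enumerate}[(a)]
\item $\bP$ is $\cN$-stable, or
\item $\bL=\C_{\bG}(z)$, where $z$ is fixed by $\cN$ and has odd prime order
$\ell\notin J\cup\{p\}$.
\end{enumerate}
Then $\eta$ is not terminal.
\end{Lemma}
\begin{proof}
In case (a) let $\ell$ be any odd prime outside $J\cup\{p\}$ (we only need finite $J$). Let $\cO$ be
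a sufficiently large finite extension of $\mathbb{Z}_\ell$. Put $L:=\bL^F$,
$\wt{\bL}:=\bL\Z(\wt{\bG})$ and $\wt{L}:=\wt{\bL}^F$. Let $\cB$ be generated by $\cN$ and the
conjugations by elements of $L$. Then $\cB$ contains the conjugations by $\wt{L}=L\wt{\bL}_0^F$.
Conversely, if $x\in\wt{X}$ induces an element of $\cB$, then it normalizes $\bP$ and $\bL$, so
$x\in\wt{L}$.

\emph{The variety.} We use Digne's restriction of scalars~\cite{Digne}, following
Ruhstorfer~\cite{Ruhstorfer}. Choose $\phi\in\cB$ of minimal positive degree and rescale degrees such
that $\deg\phi=1$. Let $m:=\deg F$ and $c:=\phi^{-m}F\in\cB_0$. Define
\[\ul{\bG}:=\{(h_i)_{i\in\mathbb{Z}}:h_i\in\bG,\ h_{i+m}=c(h_i)\}\cong\bG^m,\qquad
\ul{F}(h)_i:=\phi(h_{i+1}).\]
Then $\ul{F}$ is a Steinberg endomorphism. The map $h\mapsto h_0$ identifies $\ul{\bG}^{\ul{F}}$ with
$X$ and preserves Deligne--Lusztig characters. An element $b\in\cB$ of degree $j$ acts on $\ul{\bG}$
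by
\[(b\cdot h)_i:=(\phi^{-i}b\phi^{i-j})(h_{i-j}).\]
This is an action by algebraic automorphisms commuting with $\ul{F}$. It induces the given action on
$X$, and $F$ acts trivially. Let $\ul{\bP}=\ul{\bL}\,\ul{\mathbf{U}}$ consist of the sequences with
entries in $\bP$. It is $\cB$-stable, since $\cB_0$ normalizes $\bP$. Hence
$X\rtimes\cB/\langle F\rangle$ acts on the Deligne--Lusztig variety
\[\cY:=\{h\ul{\mathbf{U}}:h^{-1}\ul{F}(h)\in\ul{\mathbf{U}}\,\ul{F}(\ul{\mathbf{U}})\}.\]
The group $L$ acts freely on the right. Let $d_0:=\dim\cY$. The same construction for $\wt{\bG}$
gives $\wt{\cY}=\cY\times_L\wt{L}=\wt{X}\times_X\cY$.

\emph{The character of $L$.} Let $\cE_t(\wt{L})$ and $\cE_t(\wt{X})$ be the unions of the Lusztig
series whose labels have $J$-part $t$. These are unions of $\ell$-blocks, and the dual of $\wt{\bL}$
contains the centralizer of $t$. By Bonnafé--Rouquier~\cite[Théorème~11.8]{BR}, the part of
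$\mathrm{H}^*_c(\wt{\cY},\cO)$ belonging to $\cE_t(\wt{L})$ is concentrated in degree $d_0$ and
induces a Morita equivalence between these unions of blocks. The same holds after multiplying with
any $\lambda\in\Lin(\wt{X}/X)$. Let $\wt{\mu}\in\cE_t(\wt{L})$ correspond to $\wt{\eta}$. The
correspondence is injective and commutes with $\cB$ and with $\Lin(\wt{X}/X)$. Therefore \eqref{defN}
implies $\wt{\mu}^\alpha=\wt{\mu}\lambda$.

If $\lambda$ fixes $\wt{\mu}$, then it fixes $\wt{\eta}$. Conversely, let $\lambda$ fix $\wt{\eta}$.
Then some $x\in\wt{X}$ conjugates $(\wt{\bL}_0,\hat{t})$ to $(\wt{\bL}_0,\hat{t}\lambda_J)$. This $x$
satisfies \eqref{defN}, so $x\in\wt{L}$ and $\wt{\mu}=\wt{\mu}^x=\wt{\mu}\lambda$. Since
$\wt{X}/X\cong\wt{L}/L$ is cyclic, $\wt{\mu}_L$ and $\wt{\eta}_X$ are multiplicity-free with the same
number of constituents. The functor $\mathrm{H}^{d_0}_c(\cY)\otimes_L-$ sends $\wt{\mu}_L$ to
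$\wt{\eta}_X$, and the constituents of $\wt{\mu}_L$ are conjugate under $\cB$. Hence the functor
induces a $\cB$-equivariant bijection between the two sets of constituents. Let $\mu$ correspond to
$\eta$. The part of $\mathrm{H}^*_c(\cY,\cO)$ belonging to the block of $\mu$ is concentrated in
degree $d_0$ and is projective over $\cO L$, since this is true for $\wt{\cY}$.

Let $A$ and $B$ be the stabilizers of $\eta$ in $\Aut(X)$ and in $\cB/\langle F\rangle$. Then $B$
fixes $\mu$ and $A=\Inn(X)B$. Moreover, $B\cap\Inn(X)$ consists of the conjugations by elements of
$L$.

\emph{The descendant.} Suppose that $G$, $\chi$, $E$ and $k$ are as in the definition of a terminal
character. The action on $E$ gives a homomorphism $G\to A\wr S_k$. Let $H$ be the preimage of
$B\wr S_k$. Then $G=EH$ and $\Z(G)\le H<G$, and $H\cap E$ is the image of $L^k$. The kernel of the
multiplication map $X^k\rtimes H\to G$ is isomorphic to $L^k$. It acts on $\cY^k$ through the right
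action of $L^k$. For every $H$-module $W$ we thus obtain $G$-modules
$\mathrm{H}^i_c(\cY^k)\otimes_{L^k}W$.

The characters $\mu$ and $\eta$ have the same central character on $\Z(X)$. So
$\mu\times\dots\times\mu$ is an $H$-invariant character of $H\cap E$. An irreducible module $W$ above
it is the tensor product of a projective representation extending it and an irreducible projective
representation of $H/H\cap E\cong G/E$. The functor with $i=kd_0$ replaces the first factor by a
projective representation of $G$ extending $\eta\times\dots\times\eta$, and it leaves the second
factor unchanged. The other degrees give $0$. By Clifford theory, $\chi$ is the image of some
$\psi\in\Irr(H)$, and $\psi$ has the same central character on $\Z(G)$.

The Lefschetz numbers of $X^k\rtimes H$ on $\cY^k$ are integers by \cite[Proposition~3.3]{DL}. Hence
the alternating sum of our functors commutes with $\Gamma$. It also commutes with multiplication by
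$\Lin(G)$, as $E$ is perfect. This proves (D1).

\emph{The eigenvalues.} Let $W$ be an $\cO H$-lattice affording $\psi$. It defines a $G$-equivariant
local system $\mathcal{F}$ on $\mathcal{X}:=(\cY/L)^k\subseteq(\ul{\bG}/\ul{\bP})^k$. The cohomology
$\mathrm{H}^*_c(\mathcal{X},\mathcal{F})$ is concentrated in degree $kd_0$, where it is a lattice $V$
affording $\chi$. The base point $x_0\in\mathcal{X}$ is fixed by $H$, and its stalk is $W$. We claim
that $W/\ell W$ is a subquotient of $V$ as an $\cO H$-module.

In case (a), $\mathcal{X}$ is finite and $W$ is a direct summand of $V$. In case (b), the image of
$(z,\dots,z)$ is central in $H$ and acts on $W$ as a scalar. Dividing by this scalar, we obtain an
action of $\langle z\rangle$ on $(\mathcal{X},\mathcal{F})$ which commutes with $H$ and is trivial on
$W$. On the complement of the fixed point set $\mathcal{X}^z$ the group $\langle z\rangle$ acts
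freely. The compactly supported cohomology complex of this complement is therefore perfect over
$\cO\langle z\rangle$ (see \cite[Proposition~3.5]{DL}). This gives the $H$-equivariant isomorphism of
Smith theory (cf. \cite{TV})
\[\widehat{\mathrm{H}}^{-kd_0}(\langle z\rangle,V)\cong
\widehat{\mathrm{H}}^0\bigl(\langle z\rangle,R\Gamma_c(\mathcal{X}^z,\mathcal{F})\bigr)\]
between Tate cohomology groups. Since $\C_{\bG}(z)=\bL$, the point $x_0$ is isolated in
$\mathcal{X}^z$. So the right hand side has the direct summand
$\widehat{\mathrm{H}}^0(\langle z\rangle,W)=W/\ell W$. The left hand side is a subquotient of $V$,
and the claim follows.

Now let $h$, $\epsilon$ and $\omega$ be as in (D2), where we may assume that $\epsilon,\omega\in\cO$.
Write the operator $\epsilon h$ as $vy$, with $\ell$-part $v$ and $\ell'$-part $y$. Let $W'$ and $V'$
be the eigenspaces of $y$ for the $\ell'$-part of $\epsilon\omega$. Then $W'/\ell W'\ne0$ is a
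subquotient of $V'$, so $V'\ne0$. Let $\ell^a$ be the $\ell$-part of $o(\epsilon\omega)$, and suppose
that $a\ge1$. Then $v^{\ell^{a-1}}$ has an eigenvalue of order $\ell$ on $W'$. As $\ell$ is odd, this
eigenvalue is not congruent to $1$ modulo $\ell\cO$. Hence $v^{\ell^{a-1}}$ acts non-trivially on
$W'/\ell W'$, and therefore on $V'$. This proves (D2). Thus $(G,\chi)$ is not minimal, a
contradiction.
\end{proof}

We now construct suitable subgroups $\bL$. Let $R$ be as in Proposition~\ref{simple}(ii), and let
$\pi:=R\setminus\{p\}$. For part (i) we take $R=\{q\}$.

In type $A$ we first normalize $\wt{\eta}$. By Lusztig--Srinivasan~\cite{LS}, $\wt{\eta}$ is labelled
by a partition-valued function $f$ on $\overline{\mathbb{F}}_p^\times$, whose support is the set of
eigenvalues of $\wt{s}$. The group $\Lin(\wt{X}/X)$ acts on labels by the translations $x\mapsto cx$
with $c^{q_0-\varepsilon}=1$. The groups $\Gamma$ and $\cC$ act by power maps. Let $\mathcal{A}$ be
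the group of all pairs $(c,k)$ with $c^{q_0-\varepsilon}=1$ and $k\in\Gamma$ such that
$x\mapsto cx^k$ preserves $f$. Let $\Lambda$ be its subgroup of translations, and let
$d:=|\Lambda|$. Since $\mathcal{A}/\Lambda$ is abelian,
\begin{equation}\label{comm}
c^{k'-1}\equiv c'^{\,k-1}\pmod{\Lambda}\qquad\text{for }(c,k),(c',k')\in\mathcal{A}.
\end{equation}
For every $u\in\pi$ there is a pair $(c,\iota_u)\in\mathcal{A}$. After multiplying $\wt{\eta}$ by a
linear character of $u$-power order, we may assume that $c_u=1$. Then \eqref{comm} shows that
$c'_\pi\in\Lambda$ for all $(c',k')\in\mathcal{A}$. In the other types we put $d:=1$.

For $J\subseteq\pi$ let $\Omega_J$ be the multiset of the eigenvalues of $t^d=\wt{s}_J^{\,d}$ on the
natural module of the dual group. It is invariant under inversion. In type $A$ this follows from the
pairs $(c,\iota_u)$. Correspondingly, the natural module of $\wt{\bG}$ is a direct sum of
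$\wt{\bL}_0$-submodules $M_y$, where $\dim M_y$ is the multiplicity of $y$ in $\Omega_J$ for
$y\ne1$.

An element of $\cC$ has \emph{exponent} $k=\pm p^j$ if it involves the $j$-th power of the standard
Frobenius map. The sign is negative exactly when it involves the graph automorphism in type $A$. The
exponents of the elements of $\cN$ form a group $K$ which does not depend on $J$. Suppose that $z$
acts on each $M_y$ as a scalar $g(y)$. If $\alpha\in\cN$ has exponent $k$, then $\alpha(z)$ acts on
$M_{y^{1/k}}$ as $g(y)^k$.

This yields the following criterion. Let $\ell\notin J\cup\{p\}$ be an odd prime, and let $g$ be a
non-constant function from $\Omega_J$ to the $\ell$-th roots of unity such that
\begin{equation}\label{crit}
g(y^{1/k})=g(y)^k\quad(k\in K),\qquad
\begin{cases}\prod_{y\in\Omega_J}g(y)=1&\text{in type }A,\\
g(y^{-1})=g(y)^{-1}&\text{otherwise.}\end{cases}
\end{equation}
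Then $g$ defines a non-central element $z\in\bG$ of order $\ell$ which is fixed by $\cN$. (In spin
groups we take the unique lift of odd order.) Fix a primitive $\ell$-th root of unity $\zeta$. The
cocharacter with weight $j$ on the $\zeta^j$-eigenspace of $z$, for $|j|<\ell/2$, defines an
$\cN_0$-stable parabolic subgroup with Levi complement $\C_{\bG}(z)$. By Lemma~\ref{descent}(b), no
such $g$ exists for our terminal $\eta$.

\begin{Lemma}\label{disjoint}
Every element of $\Omega_\pi$ has prime power order.
\end{Lemma}
\begin{proof}
Otherwise there are $J=\{u,v\}\subseteq\pi$ and $y\in\Omega_J$ with $y_u\ne1\ne y_v$. Write
$K^\pm:=\langle K,-1\rangle=\langle q_1,-1\rangle$ with a power $q_1>1$ of $p$. The stabilizer $K_y$
of $y$ in $K^\pm$ does not contain $-1$. So it is generated by $q_1^e$ or by $-q_1^e$ for some
$e\ge1$.

Let $K_y=\langle q_1^e\rangle$. Consider the cocharacter whose weight on $M_{y^k}$ is the sign of $k$
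for $k\in K^\pm$, and whose other weights are $0$. Its parabolic subgroup and its centralizer are
$\cN$-stable. This contradicts Lemma~\ref{descent}(a).

Let $K_y=\langle-q_1^e\rangle$. Suppose first that $K_y$ is also the stabilizer of $y_u$. It acts
trivially on the $v$-th roots of unity. So we can define $g(y_u^{1/k}):=\zeta^k$ for $k\in K^\pm$,
where $\zeta$ has order $v$, and extend $g$ by $1$ to $\Omega_{\{u\}}$. This function satisfies
\eqref{crit} with $\ell=v$, which is impossible. By symmetry, $K_y$ is properly contained in the
stabilizers of both $y_u$ and $y_v$. Hence $e>1$. Since $u\ge7$ divides $q_1^e+1$, we have
$(q_1,e)\ne(2,3)$. By Zsigmondy's Theorem there is a prime $\ell$ modulo which $q_1$ has order $2e$.
It is odd, and the stabilizer in $K^\pm$ of a root of unity $\zeta$ of order $\ell$ is exactly $K_y$.
In particular $\ell\ne u,v$. Now $g(y^{1/k}):=\zeta^k$, extended by $1$, satisfies \eqref{crit} on
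$\Omega_J$. This is again impossible.
\end{proof}

We prove Proposition~\ref{simple}(ii) with $q'=r$. Let $\tau\in\Delta$ fix $\eta$ with $\tau_r=1$.

\emph{Types $B$, $C$ and $D$.} If $q=p$, then $\tau_q$ fixes $s$ and we are done. Let $q\ne p$. By
\eqref{jordan}, some $x$ in the finite dual group conjugates $(s^+,\upsilon)$ to
$((s^+)^\tau,\upsilon)$. We may assume that $x$ is an $r$-element of the derived subgroup. By
Lemma~\ref{disjoint}, the natural module of the dual group is the orthogonal sum of the fixed space
of $s_\pi$ and the commutator spaces $V_u$ of the $s_u$ for $u\in\pi$. Both $x$ and $s^+$ preserve
this decomposition.

Let $x_q$ be the $r$-element of the derived subgroup which acts as $x$ on $V_q$ and trivially on the
other summands. It is $F$-stable. Since it has odd order and the isogenies involved have kernels of
$2$-power order, relations between $x_q$ and $s^+$ can be read off from the natural module. Thus
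$x_q$ conjugates $s^+$ to $(s^+)^{\tau_q}$. Every simple factor of the centralizer of $s^+$ is
supported on a single summand. On the factors supported on $V_q$ the element $x_q$ acts as $x$, and
it centralizes the others. Hence $x_q$ fixes $\upsilon$, and $\tau_q$ fixes $\eta$ by \eqref{jordan}.
Part (i) follows from Lemma~\ref{real}(b).

\emph{Type $A$.} We show that $\tau_q$ preserves $f$, that is, it fixes $\wt{\eta}$. Both (i) and
(ii) then follow from Lemma~\ref{real}(a). Note that $f(x)$ depends only on $x^d$. So we may assume
that $q\ne p$, that $\tau_q\ne1$, and that there is some $1\ne y\in\Omega_{\{q\}}$. Let
$(c,\tau)\in\mathcal{A}$.

Suppose that $c\in\Lambda$. Then $f(x^\tau)=f(x)$ for all $x$. If $x$ lies in the support of $f$,
then $(x^d)^{\tau_q}$ equals $x^d$ or $(x^d)^\tau$ by Lemma~\ref{disjoint}. Hence $\tau_q$ preserves
$f$.

Suppose that $c\notin\Lambda$. Since $c_\pi\in\Lambda$ and $\tau$ fixes all $\pi'$-elements, $c$ is
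an $r$-element modulo $\Lambda$. In particular $r\ne p$. By \eqref{comm} we have $c^{k-1}\in\Lambda$
for $k\in K$. So $k\equiv1\pmod r$ for all $k\in K$. Therefore $-1\notin K$, and
$K=\langle k_1\rangle$ for an integer $k_1$ with $|k_1|\ge2$.

The elements $y^{-1}$ and $y^\tau$ have the same multiplicity in $\Omega_{\{q\}}$ as $y$. Assume that
one of them lies outside the orbit $y^K$. Let $g$ be $\zeta$ on $y^K$, $\zeta^{-1}$ on the other
orbit and $1$ elsewhere, where $\zeta$ has order $r$. This satisfies \eqref{crit} with $\ell=r$,
which is impossible. Hence both lie in $y^K$. Then $2r$ divides the order of $k_1$ modulo $q$, and so
it divides $|y^K|$.

If $(k_1,r)\ne(-2,3)$, Zsigmondy's Theorem provides a prime $\ell$ modulo which $k_1$ has order $r$.
Otherwise take $\ell=7$, modulo which $k_1$ has order $6$. In both cases $\ell$ is odd and
$\ell\ne p,q$, because $q\ne7$. Define $g(y^{1/k}):=\zeta^k$ for $k\in K$, where $\zeta$ has order
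$\ell$, and extend $g$ by $1$. This is well-defined and non-constant. The product of its values is
$1$, since $\ell$ divides $k_1^{|y^K|}-1$ but not $k_1-1$. So \eqref{crit} holds, and this final
contradiction completes the proof for the classical groups.

\subsection{The remaining groups}
Let $\bG$ have type $B_2$, $G_2$, $D_4$, $F_4$, $E_6$, $E_7$ or $E_8$, with $F$ arbitrary. Here we do
not need that $\eta$ is terminal.

\begin{Lemma}\label{rational}
Let $u\ge7$ be a prime with $u\ne r$ and $s_u=1$. Then every $r$-element $\sigma\in\Gamma_u$ fixes
$\eta$ and does not twist it.
\end{Lemma}
\begin{proof}
Let $a\in\Aut(X)$ be an $r$-element fixing $\eta$.

Let $u\ne p$, and let $\cE$ be the union of the Lusztig series with $u$-regular labels. By
Geck--Hiss~\cite{GH,Geck}, $\cE$ is a basic set modulo $u$. We recall the reason, since it applies to
the Suzuki and Ree groups as well. Centralizers of $u$-elements in $\bG$ and in its dual are Levi
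subgroups. Every irreducible character is, up to sign, Lusztig induced from a character $\hat{t}\mu$,
where $\hat{t}$ is linear of $u$-power order and $\mu$ has a $u$-regular label. On $u$-regular
elements $\hat{t}$ can be omitted, so $\cE$ spans. Now let a linear combination $\Theta$ of $\cE$
vanish on the $u$-regular elements. For a $u$-element $x$, the Lusztig restriction of $\Theta$ to
$\C_X(x)$ vanishes on $u$-regular elements and is invariant under multiplication by $x$. It agrees
with $\Theta$ on the $u$-section of $x$. Hence $\Theta=0$.

Since $\eta$ and $\eta^\sigma$ lie in $\cE$ and agree on $u$-regular elements, they are equal. The
generalized projective character which is dual to $\eta$ with respect to $\cE$ is $a$-invariant, and
its scalar product with $\eta$ is $1$. So there is an $a$-invariant irreducible Brauer character
$\varphi$ whose decomposition number $d_{\eta\varphi}$ is prime to $r$. Let $\widehat{\eta}$ extend
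$\eta$ to $X\rtimes\langle a\rangle$, and write $\widehat{\eta}^\sigma=\widehat{\eta}\lambda$. Then
$\widehat{\eta}$ and $\widehat{\eta}\lambda$ agree on $u$-regular elements. As $\lambda$ permutes the
extensions of $\varphi$ freely, $o(\lambda)$ divides $d_{\eta\varphi}$. Thus $\lambda=1$.

Let $u=p$. We show that every $g\in X\rtimes\langle a\rangle$ is conjugate to $g^\sigma$. Write
$g=yv$ with $p'$-part $y$ and $p$-part $v\in X$. The preimage in $\cC$ of the group of automorphisms
generated by $y$ has the form $\langle y_0\rangle\times\langle F_1\rangle$. Here $y_0$ is an
algebraic automorphism of order prime to $p$, and $F_1$ has positive degree. By
Steinberg~\cite[Section~8]{Steinberg}, $\mathbf{C}:=\C_{\bG}(y_0)$ is connected reductive, and
$\C_X(y)=\mathbf{C}^{F_1}$. The prime $p\ge7$ is good for $\mathbf{C}$. In good characteristic a
unipotent element $v\in\mathbf{C}^{F_1}$ is conjugate in $\mathbf{C}^{F_1}$ to $v^k$ whenever $k$ is
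a non-zero square modulo $p$ (Tiep--Zalesski\u{\i}~\cite{TZ}). This applies to $\sigma$, which has
odd order.
\end{proof}

We prove Proposition~\ref{simple}(i). By Lemma~\ref{rational} we may assume that $s_q\ne1$. Since
$\Gamma_q$ fixes $\eta$, some element of the Weyl group $W$ acts on an element of order $q$ of the
dual torus as a primitive root modulo $q$. As $q\ge11$ does not divide $|W|$, this element has an
eigenvalue of order $q-1$ in the reflection representation. So $q-1$ divides a degree of $W$ (see
\cite[Theorem~3.4]{Springer}). Since $q\ne13$, we get $q\in\{11,19,31\}$, and $\bG$ has type $E_7$ or
$E_8$. Moreover, this eigenvalue occurs on the center of the Levi subgroup $\C^\circ(s_q)$, which
therefore has dimension at least $4$. Hence the semisimple rank of this Levi subgroup is at most $4$,
and Lemma~\ref{real}(b) applies.

For part (ii) we call a prime $u\in R\cup\{r\}$ \emph{active} if $\Delta\cap\Gamma(\eta)$ does not fix
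$s_u$.

\begin{Lemma}\label{active}
In types $E_7$ and $E_8$ there are at most two active primes. In the other types there is at most one
active prime different from $r$.
\end{Lemma}
\begin{proof}
Assume the contrary. Choose active primes $u_1,u_2\ne r$, and in types $E_7$ and $E_8$ a third active
prime $u_3$. A group of odd order is not the union of three proper subgroups. So a single
$\tau\in\Delta\cap\Gamma(\eta)$ moves all the $s_{u_i}$. Let $x$ be the product of the $s_{u_i}$,
regarded as an element of a maximal torus of the dual group. Its order is prime to $|\Z(\bG)|$, so
its stabilizer $W_x$ is a reflection subgroup of $W$.

Consider the elements of $W$ which map $x$ to a power of itself and preserve a fixed positive system
of $W_x$. They form a group which acts faithfully on $\langle x\rangle$ and is therefore abelian. It
contains involutions $w_1,w_2$ and an $r$-element $w$ acting on $x$ as $\iota_{u_1}$, $\iota_{u_2}$
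and $\tau$. Decompose the reflection representation into the joint eigenspaces $V_{\pm\pm}$ of $w_1$
and $w_2$. The cocharacter lattice decomposes in the same way at every odd prime. The elements
$s_{u_1}$, $s_{u_2}$ and $s_{u_3}$ belong to the parts $V_{-+}$, $V_{+-}$ and $V_{++}$. Hence $w$ acts
non-trivially on these two or three spaces.

Each of these spaces has dimension at least $2$. This excludes $B_2$ and $G_2$. We embed $W(D_4)$
into $W(F_4)$ and $W(E_7)$ into $W(E_8)$. Comparing dimensions, we see that $r=3$ and that $w$ has an
eigenvalue $\omega$ of order $3$ on each of the spaces. Choose one eigenvector in each, and let $E_0$
be their complex span. In types $F_4$ and $E_6$ the group $\langle w_1,w_2\rangle$ induces an
elementary abelian group of order $4$ on $E_0$. In type $E_8$ the group $\langle w_1,w_2,-1\rangle$
induces one of order $8$.

Let $E_1\supseteq E_0$ be a maximal $\omega$-eigenspace of an element of $W$. By Springer's theory
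(see \cite{Springer,LeS}), the normalizer of $E_1$ induces on it the reflection group $G_5$, $G_{25}$
or $G_{32}$, of rank $2$, $3$ or $4$ respectively. The maximal eigenspaces containing $E_0$ are
conjugate under the pointwise stabilizer of $E_0$ (see \cite[Theorem~6.2]{Springer}). So our
elementary abelian group is induced by a subgroup of this reflection group. The space $E_0$ has
codimension at most $1$ in $E_1$, and all reflections of $G_5$, $G_{25}$ and $G_{32}$ have order $3$.
Thus the kernel of the action on $E_0$ has odd order. However, $G_5$ and $G_{25}$ have quaternion
Sylow $2$-subgroups, and $G_{32}\cong C_3\times\mathrm{Sp}_4(3)$ has $2$-rank $2$. This is a
contradiction.
\end{proof}

Let $\tau\in\Delta$ fix $\eta$, and let $u\ne r$ be inactive. Then $\tau_u=1$ or $s_u=1$. So $\tau_u$
fixes $\eta$ by Lemma~\ref{rational}. In types $E_7$ and $E_8$ the same is true for an inactive
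$u=r$, by \eqref{jordan}. Hence we may assume that $q$ is active. In types $E_7$ and $E_8$ let $q'$
be the other active prime if there is one. In all other cases let $q':=r$. If $\tau_{q'}=1$, then all
components of $\tau$ other than $\tau_q$ fix $\eta$ by Lemma~\ref{active}. So $\tau_q$ fixes $\eta$
as well. This finishes the proof of Proposition~\ref{simple}, and with it the proof of
Theorem~\ref{main}.

\section{Concluding remarks}
A power of the element in Theorem~\ref{main} has order $c(\chi)$, so the theorem contains Feit's
Conjecture. By \cite[Corollary~C]{BN}, it also says that the Boltje--Navarro invariant
$S(G,\chi,c(\chi))$ is always positive. Our argument does not verify the inductive Feit condition of
\cite{BKNT}.

Lemma~\ref{cong} is independent of the classification. For example, it applies whenever the Galois
group of the character field has a cyclic Hall $2'$-subgroup. In that case one takes for $\xi$ a
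character which is faithful on this subgroup and, if $2$ is wild, non-trivial on $I_2$.

The proof of Lemma~\ref{cong} can also be run with the contribution matrices of the trivial
subsections, as in \cite{Sambale}, in place of the Brauer lifts at the primes of even type. Their
entries are $2$-integral because these primes are odd. Under the hypothesis of the lemma one then
obtains an element $g$ with $\chi(g)\ne0$ whose order is divisible by $c(\chi)$. We do not claim that
this non-vanishing statement survives the passage from a descendant to $G$.

\end{document}
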